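\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\n}{\noindent}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}

\begin{document}

\title{Real curves, cubic graphs and cohomological invariants of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\medskip

Can one attach to every smooth curve of genus $g$ over a field $K$, in a natural and non-constant way, a Galois cohomology class of $K$? This is the existence problem for the cohomological invariants of the moduli stack $\M_g$, in the sense of Pirisi [Pi 18]. For $g\geqslant 4$, the only such invariants which have been constructed, to our knowledge, are those of Jaramillo Puentes and Pirisi [JP 25]. They need a real ground field, and they vanish over an algebraically closed one.

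We show that the answer is yes in every genus $g\geqslant 2$, over every ground field of characteristic $\neq 2$. Over an algebraically closed field, and for $g\geqslant 3$, there are invariants in the highest possible degree, $3g-3$, and at least $(\frac32-o(1))g$ of them are linearly independent.

\smallskip

The statements are in \S1. The invariants of degree $3g-3$ are Poincar\'e dual to the moduli spaces of real curves. Their values on a totally degenerate curve count, mod 2, the embeddings of its dual graph in surfaces. The counting is done in \S\S2--3, and the geometry in \S\S4--5.

In \S6 we use the trace form of the odd theta characteristics to get an invariant of degree $\leqslant g-1$ over an arbitrary ground field of characteristic $\neq2$. This second construction also applies to abelian varieties.

\bigskip

{\bf \S1. The cohomological invariants of $\M_g$.}

\medskip

1.1. {\it Definitions.}

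\smallskip

Let $k$ be a field of characteristic $\neq 2$. Homology and cohomology have coefficients in $\F_2$, unless otherwise stated. If $K$ is an extension of $k$ and $t\in K^\times$, we write $(t)$ for the class of $t$ in $H^1(K)$. Curves are smooth and proper with connected geometric fibres, except when they are called stable.

An {\it invariant of degree $i$} of $\M_g$ over $k$ ([Pi 18], Definition 2.2) is a rule $X\mapsto a(X)\in H^i(K)$, defined on the isomorphism classes of curves of genus $g$ over the extensions $K$ of $k$. It is required to commute with field extensions, and to be continuous in the following sense:

\smallskip

(1.1) {\it Let $X$ be a curve over a henselian discrete valuation $k$-algebra $R$, with residue field $\kappa$ and fraction field $K$. Then $a(X_K)$ is the image of $a(X_\kappa)$ by the map $H^i(\kappa)\simeq H^i(R)\to H^i(K)$.}

\smallskip

These invariants form a vector space $\Inv^i_k(\M_g)$. Those which come from $H^i(k)$ are called {\it constant}. The same definitions apply to the stack $\A_g$ of principally polarized abelian varieties of dimension $g$.

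An \'etale cohomology class of $\M_{g,k}$ can be pulled back to every $K$-point. This gives a map

\smallskip

(1.2) \ $H^i(\M_{g,k})\to \Inv^i_k(\M_g)$.

\smallskip

An invariant is determined by its value on the generic curve [Pi 18]. Hence, if $k$ is algebraically closed and $g\geqslant3$, we have $\Inv^i_k(\M_g)=0$ for $i>3g-3$.

\medskip

1.2. {\it Earlier results.}

\smallskip

The invariants of $\M_{1,1}$ and of $\M_2$ have been determined, cf. [Pi 17], [Pi 18], [DP 19]. In genus 3, Di Lorenzo and Pirisi [DP 24] found an invariant of degree 2. Di Lorenzo [DL 25] then obtained invariants of degrees $2,3,4,6$ from those of $\Sp_6(\F_2)$, and asked what the invariants are in general.

In higher genus, [JP 25] shows that the Stiefel--Whitney classes of the \'etale algebras of theta characteristics give non-constant invariants over $\R$, of degrees $2^{g-2}$ and $2^{g-1}$. When $g\geqslant4$, these are $0$ over any algebraically closed field, see \S6.3.

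\medskip

1.3. {\it Statement of the theorems.}

\medskip

\n {\bf Theorem 1.} {\it Assume that $k$ is algebraically closed, of characteristic $\neq2$, and that $g\geqslant 3$. Let $n_g$ be the dimension of the image of $H^{3g-3}(\M_{g,k})$ in $\Inv_k^{3g-3}(\M_g)$. Then}:

\smallskip

(a) $n_g\geqslant 1+\lfloor (g-2)/14\rfloor$. {\it In particular, $\Inv_k^{3g-3}(\M_g)\neq0$.}

\smallskip

(b) $\liminf_{g\to\infty} n_g/g\geqslant 3/2$.

\medskip

\n {\bf Theorem 2.} {\it Let $k$ be any field of characteristic $\neq2$, and let $g\geqslant2$. Each of the stacks $\M_g$ and $\A_g$ has a non-constant invariant over $k$ whose degree $m$ satisfies $1\leqslant m\leqslant g-1$. If $g\geqslant4$, one may take $3\leqslant m\leqslant g-1$.}

\medskip

Theorem 1 will be proved in \S5, and Theorem 2 in \S6.

\bigskip

{\bf \S2. Cubic graphs and their states.}

\medskip

2.1. {\it The polynomials $P_\Gamma$, $P^+_\Gamma$ and $P^-_\Gamma$.}

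\smallskip

By a {\it cubic graph} we mean a finite connected graph $\Gamma$, without loops or multiple edges, whose vertices have valency 3. Its {\it genus} $g$ is its first Betti number. It has $2g-2$ vertices and $3g-3$ edges.

An {\it angle} is a pair of edges with a common vertex. We picture it as a small arc, with one end on each of its two edges. An edge belongs to two angles at each of its endpoints. A {\it state} $s$ is the choice, for every edge, of one of the two bijections between these two pairs of angles. There are $2^{3g-3}$ states.

When the arcs are glued by means of $s$, they form closed curves, the {\it circuits} of $s$. Let $r(s)$ be their number. The circuits are the boundary components of a compact surface $\Sigma_s$, made of one disc for each vertex and one band for each edge. We say that $s$ is {\it orientable} if $\Sigma_s$ is.

A circuit may also be viewed as a closed walk in $\Gamma$. This walk is {\it reduced}: two cyclically consecutive edges are distinct. Every angle is used exactly once, so that the lengths of the circuits add up to $6g-6$.

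A {\it rotation system} is the choice of a cyclic order on the edges at each vertex. It orients every angle, and there is a unique state in which these orientations match. The map so defined is two-to-one onto the set of orientable states. Its fibres are the orbits of the simultaneous reversal of all the cyclic orders.

Define three elements of $\F_2[x]$ by
$$P^+_\Gamma=\sum_{s\ \rm orientable}x^{r(s)},\qquad P^-_\Gamma=\sum_{s\ \rm non\ orientable}x^{r(s)},\qquad P_\Gamma=P^+_\Gamma+P^-_\Gamma .$$

{\small [Up to normalization, $P_\Gamma$ and $P_\Gamma^+$ are the reductions mod 2 of the weight systems of $\mathfrak{so}_N$ and $\mathfrak{gl}_N$, with $x=N$, cf. Bar-Natan [Ba 95]. Lemma 1 below is a mod 2 form of the multiplicativity of these weight systems, cf. Vogel [Vo 11]. We give a direct proof.]\par}

\medskip

2.2. {\it Sums.}

\smallskip

Let $\Gamma$ and $\Gamma'$ be cubic graphs. Choose a vertex $v$ of $\Gamma$ such that $\Gamma-v$ is connected, for instance a leaf of a spanning tree. Let $v_1,v_2,v_3$ be its neighbours. Choose $v',v'_1,v'_2,v'_3$ in $\Gamma'$ in the same way. Remove $v$ and $v'$, and join $v_i$ to $v'_i$ for $i=1,2,3$. We get a cubic graph of genus $g(\Gamma)+g(\Gamma')-2$. We denote it by $\Gamma\#\Gamma'$; the choices will not matter.

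\medskip

\n {\bf Lemma 1.} {\it We have}

\smallskip

(2.1) \ $(x^3+x^2)\,P_{\Gamma\#\Gamma'}=P_\Gamma\, P_{\Gamma'}$,

\smallskip

(2.2) \ $(x^3+x)\,P^+_{\Gamma\#\Gamma'}=P^+_\Gamma\, P^+_{\Gamma'}$.

\medskip

\n {\it Proof of} (2.1). Let $e_i$ be the edge $vv_i$. A {\it partial state} of $\Gamma$ is a choice of bijections on the edges other than $e_1,e_2,e_3$. It assembles the angles at the vertices $\neq v$ into a certain number $c$ of closed curves, together with three arcs. Two of the six ends of these arcs lie on each $e_i$. Call the partial state {\it good} if no arc has both ends on the same $e_i$. The three arcs then form a triangle, with one arc between $e_i$ and $e_j$ for each pair $\{i,j\}$. The three angles at $v$ also form such a triangle.

Two triangles can be glued along $e_1,e_2,e_3$ in eight ways. One of them gives three closed curves, three give two, and four give one. Their total contribution is $x^3+3x^2+4x$, which is $x^3+x^2$ in $\F_2[x]$.

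Suppose on the other hand that some arc has both ends on $e_i$. Then, whatever is glued on the other side, the number of circuits does not depend on the bijection chosen on $e_i$. Such contributions cancel in pairs.

Let $f$ be the sum of the $x^c$ over the good partial states of $\Gamma$, and define $f'$ similarly for $\Gamma'$. We find that $P_\Gamma$, $P_{\Gamma'}$ and $P_{\Gamma\#\Gamma'}$ are the products of $x^3+x^2$ by $f$, $f'$ and $ff'$ respectively. This gives (2.1).

\medskip

\n {\it Proof of} (2.2). Choose cyclic orders at the vertices $\neq v$. We get $c$ closed curves and three oriented arcs. The arc which starts on $e_i$ ends on $e_{\pi(i)}$, for some permutation $\pi\in{\sf S}_3$. Let $B\in\Z[x][{\sf S}_3]$ be the sum of the $x^c\pi$ over all the choices.

The reversal of all the cyclic orders is an involution without fixed points. It preserves $c$, and replaces $\pi$ by $\pi^{-1}$. Hence
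$$B=au+2D,$$
where $a\in\Z[x]$, $u$ is the sum of the two 3-cycles, and $D$ is a $\Z[x]$-linear combination of the identity and the transpositions. For $\Gamma'$, we have similarly $B'=a'u+2D'$.

Let $\lambda:\Z[x][{\sf S}_3]\to\Z[x]$ be the linear form which sends $\pi$ to $x^{c(\pi)}$, where $c(\pi)$ is the number of cycles of $\pi$. The sum of the $x^{r(s)}$ over all the rotation systems is $\lambda(uB)$ for $\Gamma$, and it is $\lambda(B'B)$ for $\Gamma\#\Gamma'$. Now $\lambda(u^2)=2(x^3+x)$ and $\lambda(u)=2x$, while $\lambda(u\tau)=\lambda(\tau u)=2x^2$ for every transposition $\tau$. Hence
$$\lambda(uB)\equiv 2a(x^3+x),\qquad \lambda(B'B)\equiv 2aa'(x^3+x)\pmod 4.$$
Every orientable state has been counted twice. Thus $P^+_\Gamma$, $P^+_{\Gamma'}$ and $P^+_{\Gamma\#\Gamma'}$ are the products of $x^3+x$ by $a$, $a'$ and $aa'$ mod 2. This gives (2.2).

\medskip

2.3. {\it Types.}

\smallskip

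For $\Gamma$ of genus $g$, put $\delta(\Gamma)=g+1-\deg P_\Gamma$ and $\delta^+(\Gamma)=g+1-\deg P^+_\Gamma$, with the convention $\deg 0=-\infty$. By Lemma 1, the three quantities $g-2$, $\delta$ and $\delta^+$ are additive for the operation $\#$.

Let $j$ be an integer. We say that $\Gamma$ has {\it type} $(j,+)$ if $\delta=\delta^+=j$, and {\it type} $(j,-)$ if $\delta=j<\delta^+$. Then:

\smallskip

(2.3) {\it If $\Gamma$ and $\Gamma'$ have types $(j,\epsilon)$ and $(j',\epsilon')$, then $\Gamma\#\Gamma'$ has type $(j+j',\epsilon'')$, where $\epsilon''=+$ if and only if $\epsilon=\epsilon'=+$.}

\smallskip

If $\Gamma$ has type $(j,\epsilon)$, then $P_\Gamma^\epsilon$ has degree $g+1-j$, and $P_\Gamma^{-\epsilon}$ has a smaller degree. By looking at the leading terms, we get:

\smallskip

(2.4) {\it Graphs of the same genus and of pairwise distinct types give linearly independent pairs $(P^+_\Gamma,P^-_\Gamma)\in\F_2[x]\oplus\F_2[x]$.}

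\bigskip

{\bf \S3. Graphs of a given type.}

\medskip

3.1. {\it Tight maps.}

\smallskip

A {\it map} is an embedding of a cubic graph $\Gamma$ in a closed surface $\Sigma$, such that the components of the complement (the {\it faces}) are discs. It defines a state $s_0$, whose circuits are the boundaries of the faces. By Euler's formula, $r(s_0)=g-1+\chi(\Sigma)$.

Call the map {\it tight} if there is an integer $L$ such that the reduced closed walks of length $\leqslant L$ are exactly the boundaries of the faces, up to origin and direction. The next lemma is an elementary case of Thomassen's uniqueness theorem for embeddings of large edge-width [Th 90].

\medskip

\n {\bf Lemma 2.} {\it For a tight map, every state $s\neq s_0$ has $r(s)<r(s_0)$. Hence $\Gamma$ has type $(2-\chi(\Sigma),\epsilon)$, where $\epsilon=+$ if $\Sigma$ is orientable and $\epsilon=-$ if not.}

\medskip

\n {\it Proof.} The circuits of $s$ of length $\leqslant L$ are boundaries of faces. These faces are distinct, since an angle is used only once. Remove them from the list of the circuits of $s$, and from the list of the faces. The two remaining lists have the same total length. The terms of the first have length $>L$, and those of the second have length $\leqslant L$. Hence either the first list is shorter than the second, or both are empty. In the latter case $s$ and $s_0$ have the same circuits, so that $s=s_0$.

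\medskip

3.2. {\it Examples.}

\smallskip

A reduced closed walk which passes twice through a vertex has length at least twice the girth. In each example below the girth is $>L/2$. It is thus enough to check that the cycles of length $\leqslant L$ bound faces.

\smallskip

a) The tetrahedron is tight, with $L=3$. It has $g-2=1$, and type $(0,+)$.

\smallskip

b) The complete graph $K_6$ triangulates the real projective plane, and $K_7$ triangulates the torus. Truncate these two triangulations: replace each vertex by a small polygon. We get two maps $H$ and $H'$. Their faces are the small polygons, which have 5 or 6 sides, and one hexagon for each triangle.

These maps are tight, with $L=6$. Indeed, a cycle which is not a small polygon uses $p\geqslant3$ edges of the triangulation. No two of them are consecutive in the cycle, so its length is at least $2p$. If the length is 6, then $p=3$, and two of these edges are sides of a triangular face. The remaining one is the third side of that face, and the cycle is the corresponding hexagon.

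The graph $H$ has 30 vertices, hence $g-2=14$. Its type is $(1,-)$. The graph $H'$ has 42 vertices, hence $g-2=20$. Its type is $(2,+)$.

\smallskip

c) Let $L\geqslant7$. Tile the hyperbolic plane by regular $L$-gons, three at each vertex. Consider a cycle of the tiling which encloses $f$ faces. Suppose that its interior angle is $2\pi/3$ at $p$ vertices and $4\pi/3$ at $p'$ vertices. The Gauss--Bonnet formula gives $p-p'=6+f(L-6)$. Hence the cycle has length $>L$ unless $f=1$.

The group of orientation-preserving symmetries of the tiling is finitely generated and linear, hence residually finite. It is transitive on the vertices, and only finitely many of its elements move a given vertex by a graph distance $\leqslant L$. It therefore has a normal subgroup $\Lambda$ of finite index whose non-trivial elements move every vertex by a distance $>L$. The group $\Lambda$ acts freely on the plane, and the quotient is a map $M_L$ on a closed orientable surface. This map is tight, because its closed walks of length $\leqslant L$ lift to closed walks.

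Let $g_L$ be the genus of the graph $M_L$. There are $6(g_L-1)/L$ faces. Hence $M_L$ has type $(b_L,+)$, where $b_L$ is even and

\smallskip

(3.1) \ $b_L=g_L+1-6(g_L-1)/L\ \geqslant\ (1-6/L)(g_L-2)>0$.

\medskip

3.3. {\it The span of the pairs $(P^+_\Gamma,P^-_\Gamma)$.}

\smallskip

Let $v_g$ be the dimension of the $\F_2$-vector space spanned by the pairs $(P_\Gamma^+,P_\Gamma^-)$, where $\Gamma$ runs through the cubic graphs of genus $g\geqslant3$.

\medskip

\n {\bf Theorem 3.} {\it We have $v_g\geqslant 1+\lfloor (g-2)/14\rfloor$, and $\liminf v_g/g\geqslant 3/2$.}

\medskip

\n {\it Proof.} By (2.4), it is enough to count types. Adding a tetrahedron raises the genus by 1 and preserves the type. Hence a type which occurs in some genus occurs in all higher genera. In particular $(0,+)$ occurs for every $g\geqslant3$. The sum of $j\geqslant 1$ copies of $H$ shows that $(j,-)$ occurs as soon as $14j\leqslant g-2$. This proves the first inequality.

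Fix $L\geqslant7$, and put $b=b_L$ and $J=\lfloor(1-6/L)(g-2-14b)\rfloor$. Let $1\leqslant j\leqslant J$, and write $j=qb+i$ with $q\geqslant0$ and $1\leqslant i\leqslant b$. By (2.3), the sum of $q$ copies of $M_L$ and $i$ copies of $H$ has type $(j,-)$. By (3.1), its genus $g'$ satisfies
$$g'-2=q(g_L-2)+14i\leqslant \frac{j}{1-6/L}+14b\leqslant g-2.$$
If $j$ is even, so is $i$. We may then replace the $i$ copies of $H$ by $i/2$ copies of $H'$. This lowers the genus, and gives the type $(j,+)$.

Hence $v_g\geqslant J+\lfloor J/2\rfloor$, and $\liminf v_g/g\geqslant\frac32(1-6/L)$. As $L$ is arbitrary, the theorem follows.

\bigskip

{\bf \S4. Real curves and tori of Dehn twists.}

\medskip

In this section the ground field is $\C$. We fix $g\geqslant3$ and put $d=3g-3$.

\medskip

4.1. {\it The classes $\rho_r^\epsilon$.}

\smallskip

Let $S$ be a closed oriented surface of genus $g$, and $\T$ its Teichm\"uller space. Let $G$ be the mapping class group of $S$, and $G^*$ the extended one, in which the orientation may be reversed. We use the following standard facts, cf. [FM 12] for the first and [Ea 71], [SS 89] for the second.

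\smallskip

(4.1) {\it The manifold $\T$ is diffeomorphic to $\R^{2d}$. The group $G^*$ acts properly on it, and the stabilizer of a point $X$ is the isometry group of the hyperbolic surface $X$. The group $G$ has a torsion-free normal subgroup $G'$ of finite index. The analytic stack of $\M_g$ is $[\T/G]$, so that $H^i(\M_{g,\C})=H^i(G)$.}

\smallskip

(4.2) {\it Let $\sigma$ be an element of order $2$ of $G^*-G$. Its fixed set $\T^\sigma$ is a closed connected submanifold of $\T$, of dimension $d$.}

\smallskip

If $X\in\T^\sigma$, then $\sigma$ acts on $X$ as an antiholomorphic involution, so that $X$ is a real curve. Let $r$ be the number of its ovals, i.e. of the components of $X^\sigma$. Put $\epsilon=+$ if the surface $X/\sigma$ is orientable, and $\epsilon=-$ if not. The pair $(r,\epsilon)$ depends only on the conjugacy class of $\sigma$.

Let $Z_r^\epsilon$ be the disjoint union of the $\T^\sigma$, for all the $\sigma$ with given $(r,\epsilon)$. The group $G$ acts on $Z^\epsilon_r$. The map $Z_r^\epsilon\to\T$ is equivariant. It is also proper, since a compact subset of $\T$ meets only finitely many $\T^\sigma$.

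Choose a closed $(d+1)$-connected manifold $E$ on which the finite group $G/G'$ acts freely, for instance a Stiefel manifold. Then $G$ acts freely and properly on $E\times\T$. The quotient $B$ is a manifold, and $H^d(B)=H^d(G)$. The map

\smallskip

(4.3) \ $(E\times Z_r^\epsilon)/G\ \to\ B$

\smallskip

\n is a proper map of manifolds, of codimension $d$. We denote its Poincar\'e dual by
$$\rho_r^\epsilon\in H^d(G)=H^d(\M_{g,\C}).$$
Since the coefficients are in $\F_2$, no orientation is needed.

\smallskip

{\small [This is the analogue for $G$ of the geometric cycles of Millson and Raghunathan [MR 81] for arithmetic groups.]\par}

\medskip

4.2. {\it The value of $\rho^\epsilon_r$ on a torus.}

\smallskip

Let $\Gamma$ be a cubic graph of genus $g$. Choose a decomposition of $S$ into pairs of pants whose dual graph is $\Gamma$. It has one curve $\gamma_e$ for each edge $e$. The Dehn twists along the $\gamma_e$ generate a subgroup $A\simeq\Z^d$ of $G$. Let $[A_\Gamma]\in H_d(G)$ be the image of the non-zero element of $H_d(A)$.

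\medskip

\n {\bf Theorem 4.} {\it For $\epsilon=\pm$, we have} \ $\sum_r\langle\rho_r^\epsilon,[A_\Gamma]\rangle\,x^r=P_\Gamma^\epsilon$.

\medskip

The proof rests on the correspondence between real structures and ribbon structures on $\Gamma$. This correspondence is familiar from patchworking; see Bertrand, Brugall\'e and Renaudineau [BBR 17], \S2.

\medskip

\n {\it Proof.} A hyperbolic pair of pants has three {\it seams}, the common perpendiculars to two of its boundary circles. They cut it into two congruent hexagons, and there is a reflection which fixes the seams and exchanges the hexagons. On each boundary circle, the feet of the two seams are diametrically opposite.

Let $(\ell_e,\theta_e)$ be Fenchel--Nielsen coordinates on $\T$ for the curves $\gamma_e$. We normalize them so that the Dehn twist along $\gamma_e$ adds 1 to $\theta_e$, and so that the feet of the seams on the two sides of $\gamma_e$ coincide if and only if $\theta_e\in\frac12\Z$.

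Choose numbers $\ell^0_e$ which are {\it pairwise distinct} and lie in the interval $]0,1[$. Let $\tilde T\simeq\R^d$ be the submanifold of $\T$ on which $\ell_e=\ell_e^0$ for all $e$. The quotient $T=\tilde T/A$ is a torus. Since $E$ is highly connected, there is a smooth $A$-equivariant map $\tilde T\to E$. It gives a map $T\to B$, which induces the inclusion $A\to G$ on fundamental groups, hence represents $[A_\Gamma]$.

The fibre product of $T\to B$ with (4.3) is the set of the pairs $(\sigma,X)\in Z_r^\epsilon$ such that $X\in\tilde T$, taken modulo $A$. We determine these pairs, check transversality, and count.

\smallskip

(i) {\it A point $X\in\tilde T$ has an orientation-reversing isometry if and only if all its $\theta_e$ lie in $\frac12\Z$. That isometry is then unique, and it is an involution.}

\smallskip

Let $\sigma$ be such an isometry. By the collar theorem ([Bu 92], \S4.1), distinct simple closed geodesics of length $<1$ are disjoint. As the family $(\gamma_e)$ is maximal, $\sigma$ permutes the $\gamma_e$. As their lengths are distinct, $\sigma$ preserves each of them. Since $\Gamma$ has no loops or multiple edges, a pair of pants has three distinct boundary curves, and is determined by them. Hence $\sigma$ preserves each pair of pants, and each of its boundary circles. It follows that $\sigma$ fixes the seams pointwise, so that it acts on each pair of pants by the reflection above.

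Conversely, the two reflections on the two sides of $\gamma_e$ agree on $\gamma_e$ if and only if they have the same fixed points there, i.e. if and only if $\theta_e\in\frac12\Z$.

\smallskip

(ii) {\it At such a point $X=(\ell^0,\theta^0)$, the manifolds $\tilde T$ and $\T^\sigma$ are transversal.}

\smallskip

For every $\ell$, the reflections glue together on the surface $(\ell,\theta^0)$. By continuity, the mapping class so obtained is always $\sigma$. Hence $\T^\sigma$ contains the submanifold $\theta=\theta^0$. Both have dimension $d$, so they coincide near $X$. That submanifold is transversal to $\tilde T$, which is given by $\ell=\ell^0$.

\smallskip

(iii) {\it Modulo $A$, the points of} (i) {\it correspond bijectively to the states $s$ of $\Gamma$, and $X/\sigma$ is homeomorphic to $\Sigma_s$.}

\smallskip

The seams correspond to the angles of $\Gamma$. The two values of $\theta_e$ in $\frac12\Z/\Z$ give the two bijections between the seams which end on either side of $\gamma_e$. This is the required correspondence. The quotient $X/\sigma$ is made of one hexagon for each vertex, and these hexagons are glued along the arcs $\gamma_e/\sigma$ as prescribed by $s$. The ovals of $X$ are the components of the union of the seams, i.e. the circuits of $s$.

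\smallskip

By (i) and (ii), $T\to B$ is transversal to (4.3). Hence $\langle\rho_r^\epsilon,[A_\Gamma]\rangle$ is the number of points of the fibre product, mod 2. By (iii), this is the coefficient of $x^r$ in $P^\epsilon_\Gamma$.

\medskip

\n {\bf Corollary.} {\it The classes $[A_\Gamma]$ span a subspace of $H_{3g-3}(G,\F_2)$ of dimension $\geqslant v_g$. In particular, they are not all $0$.}

\medskip

\n {\it Remark.} The analogous classes with {\it rational} coefficients were studied by Chan, Galatius and Payne [CGP 16]. They are governed by the trivalent part of Kontsevich's graph complex. They are known not to be all zero for $g=3,6,10$, cf. [CGP 21], but they do all vanish in some genera, for instance $g=4$.

\bigskip

{\bf \S5. Proof of Theorem 1.}

\medskip

5.1. {\it The linear forms $\phi_\Gamma$.}

\smallskip

We keep the notation $d=3g-3$. Let $\Gamma$ be a cubic graph of genus $g$. Take one projective line for each vertex, and glue the points $0,1,\infty$ of these lines according to the edges of $\Gamma$. We get a stable curve $C_\Gamma$ over $\Z$.

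Let $R$ be a strictly henselian local ring in which 2 is invertible. Let $\mathcal O_R$ be the strict henselization of $\overline\M_{g,R}$ at the point of the closed fibre defined by $C_\Gamma$. By [DM 69], $\overline\M_g$ is smooth over $\Z$, and there are \'etale coordinates $t_e$ over $R$, one for each node of $C_\Gamma$, such that the boundary has equation $\prod t_e=0$. Put
$$U_R=\Spec\mathcal O_R[1/\textstyle\prod t_e].$$
By relative purity ([SGA 4], XVI, \S3), $H^d(U_R)$ has order 2, and is generated by the cup-product $\prod_e(t_e)$. The morphism $U_R\to\M_{g,R}$ thus gives a linear form
$$\phi_\Gamma:H^d(\M_{g,R})\to\F_2.$$

(5.1) {\it The form $\phi_\Gamma$ is compatible with the base change from $R$ to an algebraically closed field $k$.}

\smallskip

\n Indeed, the $k$-point $C_\Gamma$ specializes to the closed point of $\Spec\mathcal O_R$. This gives a morphism $U_k\to U_R$ over $\M_{g,R}$, which preserves the $t_e$.

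\smallskip

(5.2) {\it If $R=k$ is an algebraically closed field, $\phi_\Gamma$ vanishes on the kernel of} (1.2).

\smallskip

\n Indeed, let $F$ be the fraction field of $\mathcal O_k$, and let $X$ be the curve over $F$ given by $U_k\to\M_{g,k}$. The value on $X$ of the invariant defined by a class $z$ is $\phi_\Gamma(z)\prod_e(t_e)$. The class $\prod_e(t_e)$ is not $0$ in $H^d(F)$, since its iterated residue is 1.

\smallskip

(5.3) {\it If $R=\C$, we have} $\phi_\Gamma(z)=\langle z,[A_\Gamma]\rangle$.

\smallskip

\n Indeed, the restriction of $z$ to a small punctured polydisc $0<|t_e|<\eta$ is $\phi_\Gamma(z)$ times the generator $\prod_e(t_e)$. By Picard--Lefschetz, the monodromy around $t_e=0$ is the Dehn twist along the vanishing cycle $\gamma_e$ ([ACG 11], chap.~X, \S9). Hence the torus $|t_e|=\eta/2$ represents $[A_\Gamma]$.

\medskip

5.2. {\it Change of ground field.}

\medskip

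\n {\bf Lemma 3.} {\it Let $k$ be algebraically closed, of characteristic $\neq2$. For every $z\in H^d(\M_{g,\C})$, there is a class $z_k\in H^d(\M_{g,k})$ such that $\phi_\Gamma(z_k)=\phi_\Gamma(z)$ for all $\Gamma$.}

\medskip

\n {\it Proof.} \'Etale cohomology is invariant under extensions of algebraically closed fields. Hence $z$ comes from $H^d(\M_{g,\overline\Q})$. If $k$ has characteristic 0, we pull this class back to $k$, and apply (5.1).

Suppose that $k$ has characteristic $p>2$. Let $R\subset\overline\Q$ be a valuation ring with residue field $\overline\F_p$, and let $j:\Spec\overline\Q\to\Spec R$ be its generic point. The localizations of $R$ are strictly henselian, with fraction field $\overline\Q$. Hence $j_*\F_2=\F_2$, and the higher direct images are $0$. By the smooth base change theorem ([SGA 4], XVI, \S1), the same holds for the morphism $\M_{g,\overline\Q}\to\M_{g,R}$; this statement is local for the \'etale topology, so it applies to the stack $\M_g$. Thus
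$$H^d(\M_{g,R})\simeq H^d(\M_{g,\overline\Q}).$$
We may therefore extend $z$ to $\M_{g,R}$, and pull it back by $R\to\overline\F_p\to k$. By (5.1), the values of the $\phi_\Gamma$ are unchanged.

\medskip

5.3. {\it End of the proof of Theorem $1$.}

\smallskip

Apply Lemma 3 to the classes $\rho_r^\epsilon$. By (5.3) and Theorem 4, we get classes $\rho_{r,k}^\epsilon\in H^d(\M_{g,k})$ such that
$$\sum_r\phi_\Gamma(\rho^\epsilon_{r,k})\,x^r=P^\epsilon_\Gamma\qquad\hbox{for all $\Gamma$ and $\epsilon$.}$$
The matrix $(\phi_\Gamma(\rho^\epsilon_{r,k}))$ therefore has rank $v_g$. By (5.2), the forms $\phi_\Gamma$ factor through the image of $H^d(\M_{g,k})$ in $\Inv^d_k(\M_g)$. Hence $n_g\geqslant v_g$, and Theorem 1 follows from Theorem 3.

\medskip

\n {\it Remarks.}

1. The simplest of these invariants comes from $\rho^+_{g+1}$, which is dual to the space of real curves with the maximal number of ovals. It is non-zero for every $g\geqslant3$, since it takes the value 1 on a graph of type $(0,+)$.

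2. There are $\lfloor(3g+4)/2\rfloor$ topological types of real curves of genus $g$, cf. [SS 89]. Hence the constant $3/2$ cannot be improved by using the classes $\rho_r^\epsilon$ only.

3. By Hensel's lemma, the curve $X$ in the proof of (5.2) has infinitely many $F$-points. Hence the lower bounds of Theorem 1 also hold for the invariants of degree $3g-3$ of $\M_{g,n}$, for every $n$.

\bigskip

{\bf \S6. The trace form of the odd theta characteristics.}

\medskip

In this section $k$ is any field of characteristic $\neq2$, and $g\geqslant2$.

\medskip

6.1. {\it The Witt invariant $b$.}

\smallskip

Let $W(K)$ be the Witt ring of a field $K\supset k$, and $I(K)$ its fundamental ideal. We use Milnor's conjecture on quadratic forms, proved in [OVV 07]: for every $m$, there is a natural isomorphism
$$e_m:I^m(K)/I^{m+1}(K)\to H^m(K),$$
which sends $\langle1,-a_1\rangle\cdots\langle1,-a_m\rangle$ to $(a_1)\cdots(a_m)$.

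Let $\Theta$ be the set of the quadratic forms on $\F_2^{2g}$ of Arf invariant 1 whose polar form is the standard symplectic form. It has $n=2^{g-1}(2^g-1)$ elements, and $\Sp_{2g}(\F_2)$ acts on it.

Let $X$ be a principally polarized abelian variety of dimension $g$ over $K$, or a curve of genus $g$, which we then replace by its Jacobian. The 2-torsion of $X$, with its Weil pairing, gives a homomorphism from the absolute Galois group of $K$ to $\Sp_{2g}(\F_2)$. Hence $\Theta$ defines an \'etale $K$-algebra of rank $n$. For a curve, it is the algebra of the odd theta characteristics [Mu 71]. Let $q_X$ be its trace form, and put
$$b(X)=q_X-n\langle1\rangle\ \in\ I(K).$$

\medskip

6.2. {\it A test curve.}

\smallskip

Let $F=\bar k(t_1,\dots,t_{g+1})$, and let $X_0$ be the hyperelliptic curve
$$y^2=(x^2-t_1)\cdots(x^2-t_{g+1})$$
over $F$. For $J\subset\{1,\dots,g+1\}$, put $\pi_J=\prod_{i\in J}\langle1,t_i\rangle$.

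Test curves of this kind are used in [JP 25] to compute Stiefel--Whitney classes. Here we keep the Witt class itself. We compute it from the orbits of a group generated by commuting reflections, as is done in [Se 03] for symmetric groups and in [BS 19] for the 27 lines.

\medskip

\n {\bf Lemma 4.} {\it We have $b(X_0)=\sum_{|J|=g-1}\pi_J$ in $W(F)$. This class does not belong to $I^g(F)$.}

\medskip

\n {\it Proof.} Note that $-1$ and $2$ are squares in $F$. In particular $2=0$ in $W(F)$, and $b(X_0)=q_{X_0}$ since $n$ is even.

The set $\Omega$ of the branch points is the union of the $g+1$ pairs $\{\pm\sqrt{t_i}\}$. The Galois group acts on it through the group generated by the corresponding $g+1$ transpositions. The odd theta characteristics correspond to the subsets $Y$ of $\Omega$ with $|Y|\equiv g-1\pmod4$, where $Y$ is identified with $\Omega-Y$ ([Do 12], \S5.2).

Let $J$ be the set of the $i$ such that $Y$ contains exactly one of $\pm\sqrt{t_i}$. Put $h=g+1-|J|$, and suppose that $Y$ contains $a$ of the $h$ other pairs. The congruence on $|Y|$ means that $h$ is even and that $a\equiv h/2+1\pmod 2$. This excludes $h=0$, so that $h\geqslant2$.

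The Galois orbit of $Y$ is determined by $J$ and by the set of these $a$ pairs. It does not contain $\Omega-Y$, because $h>0$. The corresponding factor of the \'etale algebra is $F(\sqrt{t_i},\,i\in J)$, whose trace form is $\pi_J$.

For a given $J$, with $h$ even and $\geqslant2$, there are $2^{h-1}$ sets of pairs of the required parity. After identifying $Y$ with its complement, we get $2^{h-2}$ orbits. Only the terms with $h=2$ remain in $W(F)$, and this gives the formula.

Thus $b(X_0)$ lies in $I^{g-1}(F)$, and its image by $e_{g-1}$ is $\sum_{|J|=g-1}\prod_{i\in J}(t_i)$. This class is not $0$, as one sees by taking the successive residues at $t_1,\dots,t_{g-1}$.

\medskip

6.3. {\it End of the proof of Theorem $2$.}

\smallskip

Consider one of the two stacks $\M_g$ and $\A_g$. Let $m$ be the largest integer such that $b(X)\in I^m(K)$ for all the extensions $K$ of $k$ and all the $K$-points $X$ of that stack. By Lemma 4, $m$ exists and $1\leqslant m\leqslant g-1$. Put
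$$a(X)=e_m(b(X))\in H^m(K).$$
This rule commutes with field extensions. It is not identically $0$, by the maximality of $m$.

It satisfies (1.1). Indeed, if $X$ is defined over $R$, so are the \'etale algebra and its trace form. Hence $b(X_K)$ is the image of $b(X_\kappa)$ by the map $W(\kappa)\simeq W(R)\to W(K)$. That map sends $I^m(\kappa)$ into $I^m(K)$ and commutes with $e_m$, as one checks on Pfister forms.

The invariant $a$ is not constant. Indeed, take the curve $y^2=\prod(x-u_i)$ over $K=k(u_1,\dots,u_{2g+2})$. The 2-torsion of its Jacobian is rational, so that $b$ and $a$ vanish on it. Since $H^m(k)\to H^m(K)$ is injective, a constant $a$ would be identically $0$.

Suppose finally that $g\geqslant4$. The group $\Sp_{2g}(\F_2)$ is then perfect, with trivial Schur multiplier [St 81]. Hence its cohomology mod 2 is $0$ in degrees 1 and 2. By Serre's formula for the Hasse--Witt invariant of a trace form [Se 84], we get $w_1(q_X)=0$ and $w_2(q_X)=0$. Thus $q_X$ and $n\langle1\rangle$ have the same rank, discriminant and Hasse--Witt invariant. Their difference lies in $I^3(K)$, and $m\geqslant3$. This concludes the proof.

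\medskip

\n {\bf Corollary.} {\it The stacks $\M_4$ and $\A_4$ have non-constant invariants of degree $3$ over every field of characteristic $\neq2$.}

\medskip

\n {\it Remark.} For $g\geqslant4$, the last step of the proof applies to the trace form of any finite $\Sp_{2g}(\F_2)$-set. When $-1$ is a square, the total Stiefel--Whitney class is trivial on $I^3$ ([Mi 70], \S3). This is why the invariants of [JP 25] disappear over an algebraically closed field, while $b$ does not.

\bigskip

{\bf \S7. Questions.}

\medskip

Theorems 1 and 2 are lower bounds; they do not determine $\Inv_k(\M_g)$.

For $g\geqslant5$, we do not know the integer $m$ of \S6.3. Lemma 4 suggests that it is $g-1$. This amounts to saying that $b(X)$ always lies in $I^{g-1}(K)$.

For a fixed $i>0$ and an algebraically closed field $k$, is $\Inv^i_k(\M_g)$ equal to $0$ when $g$ is large? And which degrees between $g-1$ and $3g-3$ do occur?

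\bigskip

\begin{center}
{\bf Bibliography}
\end{center}

\n [ACG 11] E. Arbarello, M. Cornalba \& P. Griffiths, {\it Geometry of Algebraic Curves}, vol.~II, Springer-Verlag, 2011.

\n [Ba 95] D. Bar-Natan, {\it On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

\n [BBR 17] B. Bertrand, E. Brugall\'e \& A. Renaudineau, {\it Haas' theorem revisited}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017), article 9.

\n [BS 19] E. Bayer-Fluckiger \& J-P. Serre, {\it Lines on cubic surfaces, Witt invariants and Stiefel-Whitney classes}, arXiv preprint, 2019.

\n [Bu 92] P. Buser, {\it Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\n [CGP 16] M. Chan, S. Galatius \& S. Payne, {\it The tropicalization of the moduli space of curves II: Topology and applications}, arXiv:1604.03176.

\n [CGP 21] \ ----- , {\it Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. 34 (2021), 565--594.

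\n [DL 25] A. Di Lorenzo, {\it Cohomological invariants of $\M_{3,n}$ via level structures}, arXiv:2509.09661.

\n [DM 69] P. Deligne \& D. Mumford, {\it The irreducibility of the space of curves of given genus}, Publ. Math. IHES 36 (1969), 75--109.

\n [Do 12] I.V. Dolgachev, {\it Classical Algebraic Geometry: a modern view}, Cambridge Univ. Press, 2012.

\n [DP 19] A. Di Lorenzo \& R. Pirisi, {\it A complete description of the cohomological invariants of even genus hyperelliptic curves}, arXiv:1911.04005.

\n [DP 24] \ ----- , {\it The Brauer groups of moduli of genus three curves, abelian threefolds and plane curves}, arXiv:2402.06620.

\n [Ea 71] C.J. Earle, {\it On the moduli of closed Riemann surfaces with symmetries}, Ann. of Math. Studies 66 (1971), 119--130.

\n [FM 12] B. Farb \& D. Margalit, {\it A Primer on Mapping Class Groups}, Princeton Univ. Press, 2012.

\n [JP 25] A. Jaramillo Puentes \& R. Pirisi, {\it Cohomology classes on moduli of curves from theta characteristics}, arXiv:2502.21305.

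\n [Mi 70] J. Milnor, {\it Algebraic $K$-theory and quadratic forms}, Invent. math. 9 (1970), 318--344.

\n [MR 81] J. Millson \& M.S. Raghunathan, {\it Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. 90 (1981), 103--123.

\n [Mu 71] D. Mumford, {\it Theta characteristics of an algebraic curve}, Ann. Sci. ENS 4 (1971), 181--192.

\n [OVV 07] D. Orlov, A. Vishik \& V. Voevodsky, {\it An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007), 1--13.

\n [Pi 17] R. Pirisi, {\it Cohomological invariants of hyperelliptic curves of even genus}, Algebraic Geometry 4 (2017), 424--443.

\n [Pi 18] \ ----- , {\it Cohomological invariants of algebraic stacks}, Trans. A.M.S. 370 (2018), 1885--1906.

\n [Se 84] J-P. Serre, {\it L'invariant de Witt de la forme ${\rm Tr}(x^2)$}, Comment. Math. Helv. 59 (1984), 651--676.

\n [Se 03] \ ----- , {\it Cohomological invariants, Witt invariants and trace forms}, notes by S. Garibaldi, University Lecture Series 28, A.M.S., 2003, 1--100.

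\n [SGA 4] M. Artin, A. Grothendieck \& J-L. Verdier, {\it Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome 3, Lecture Notes in Math. 305, Springer-Verlag, 1973.

\n [SS 89] M. Sepp\"al\"a \& R. Silhol, {\it Moduli spaces for real algebraic curves and real abelian varieties}, Math. Z. 201 (1989), 151--165.

\n [St 81] R. Steinberg, {\it Generators, relations and coverings of algebraic groups II}, J. Algebra 71 (1981), 527--543.

\n [Th 90] C. Thomassen, {\it Embeddings of graphs with no short noncontractible cycles}, J. Combin. Theory Ser. B 48 (1990), 155--177.

\n [Vo 11] P. Vogel, {\it Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011), 1292--1339.

\end{document}
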